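\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\normalfont(\roman*)}

\def\Ch{\operatorname{Ch}}
\def\Ecal{\mathcal{E}}
\def\Scal{\mathcal{S}}
\def\eps{\varepsilon}
\def\la{\lambda}
\def\Om{\Omega}

\begin{document}

\title{The lower bound theorem for all faces of polyhedral manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Give a face $F$ of a polyhedral manifold the \emph{excess} $f_0(F)-\dim F-1$. For each $k$, we show that the number of $k$-faces, plus the total excess of the faces of dimensions $k$ and $k+1$, is at least the number of $k$-faces of a stacked sphere with the same dimension and number of vertices. This extends Barnette's lower bound theorem to nonsimplicial manifolds for faces of every dimension, solving a problem raised by Kalai in 1987. The defect in each inequality is bounded below by the defects of any facet, and equality forces the toric $g_2$ to vanish. The proof is combinatorial and applies to every finite abstract polytope whose faces form a lattice.
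\end{abstract}

\maketitle

\section{Introduction}
The \emph{lower bound theorem} states that stacked polytopes minimize all face numbers among simplicial $d$-polytopes with a given number of vertices. Barnette proved it for polytopes~\cite{Bar71,Bar73b} and for triangulated manifolds~\cite{Bar73a}, and it was later extended to simplicial pseudomanifolds~\cite{Fog88,Tay95}. Using a rigidity theorem of Whiteley~\cite{Whi84}, Kalai~\cite{Kal87} showed that the bound on edges holds for all convex polytopes if the diagonals needed to triangulate the $2$-faces are counted as edges. In~\cite[Section~10]{Kal87}, he conjectured that this remains true for polyhedral manifolds, and that the bounds on higher faces extend as well, with correction terms for the faces that are not simplices.

In this paper we prove such an extension for faces of every dimension. The inequalities are stated in Section~\ref{sec:intro:bounds} and refined in Section~\ref{sec:intro:mono}. They follow from an estimate on contracting a connected set of vertices, which we describe in Section~\ref{sec:intro:contr}.

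\subsection{Lower bounds}\label{sec:intro:bounds}
We work with the following class of posets.
\begin{definition}
A \emph{$d$-lattice} is a finite graded lattice $L$ of rank $d+1$ such that each interval of rank $2$ has four elements, and each interval of rank at least $3$ stays connected when its two endpoints are removed.
\end{definition}
The face lattice of a convex $d$-polytope is a $d$-lattice. So is the face poset, with a maximum adjoined, of a \emph{polyhedral $(d-1)$-manifold}, by which we mean a regular cell decomposition of a closed connected manifold in which any two closed cells meet in a (possibly empty) cell. Gorenstein$^\ast$ lattices and normal simplicial pseudomanifolds give further examples.

The elements of $L$ are called \emph{faces}, and a face of rank $k+1$ has \emph{dimension} $k$. \emph{Facets} and \emph{ridges} are the faces of dimensions $d-1$ and $d-2$. We identify each face with its set of vertices. The maximum of $L$ is the set $V$ of all vertices, and we regard it as a $d$-face. Let $f_k(L)$ be the number of $k$-faces, and set
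\begin{equation*}
 e(F):=|F|-\dim F-1,\qquad e_k(L):=\sum_{\dim F=k}e(F).
\end{equation*}
The \emph{excess} $e(F)$ is nonnegative, and it vanishes when $F$ is a simplex.

\begin{theorem}[Lower bound theorem]\label{thm:main}
Let $L$ be a $d$-lattice with $d\geq2$. Then
\begin{align}
 f_k+e_k+e_{k+1}&\geq \binom dk f_0-k\binom{d+1}{k+1}\qquad\text{for $1\leq k\leq d-2$,}\label{eq:main}\\
 f_{d-1}+e_{d-1}&\geq (d-1)f_0-(d+1)(d-2).\label{eq:facets}
\end{align}
\end{theorem}
The right hand sides are the face numbers of a stacked $d$-polytope with $f_0$ vertices, so in the simplicial case we recover Barnette's theorem. For $k=1$, the inequality says that Stanley's toric $g_2$~\cite{Sta87} is nonnegative. Inequality~\eqref{eq:facets} has a self-dual form, in terms of the number $f_{0,d-1}=e_{d-1}+df_{d-1}$ of vertex--facet incidences.

\begin{corollary}\label{cor:inc}
Every $d$-lattice with $d\geq2$ satisfies
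\begin{equation*}
f_{0,d-1}\geq(d-1)(f_0+f_{d-1})-(d+1)(d-2).
\end{equation*}
\end{corollary}

\begin{remark}
The weights in Theorem~\ref{thm:main} are our own normalization and are not quoted from~\cite{Kal87}. Any version with larger weights follows at once. For $k\geq2$, none of the weights on $e_k$ and $e_{k+1}$ can be lowered; see Example~\ref{ex:sharp}.
\end{remark}

\begin{remark}
For simplicial complexes, the \emph{McMullen--Perles--Walkup reduction} (see~\cite{Bar73b,Kal87}) derives all the bounds from the case $k=1$ by summing over vertex links. For general $L$, this sum contains terms of the wrong sign; see~\eqref{eq:MPW}. Thus the bound on edges does not give the other bounds in this way, even for convex polytopes. Our proof treats all $k$ together.
\end{remark}

\begin{remark}
For a polyhedral $3$-sphere, Euler's formula for facets and vertex figures gives $f_{0,3}\leq 4f_2-4f_3$ and $f_{0,3}\leq4f_1-4f_0$. Corollary~\ref{cor:inc} then gives $2(f_1+f_2)\geq5(f_0+f_3)-10$. So the lower bound $5/2$ on the \emph{fatness} of $4$-polytopes~\cite{Zie02} holds for $3$-spheres, a point left open in~\cite{BZ17}. Lower bounds of a different kind, on $f_k$ itself for polytopes with at most $2d$ vertices, were proved in~\cite{Xue21}.
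\end{remark}

\subsection{Monotonicity and equality}\label{sec:intro:mono}
For $0\leq k\leq d$, define the \emph{defect}
\begin{equation*}
 \delta_k(L):=f_k(L)+e_k(L)+e_{k+1}(L)-\binom{d+1}{k+1}-\binom dk e(V).
\end{equation*}
Since $e_d(L)=e(V)$, we have $\delta_0(L)=\delta_d(L)=0$, and Theorem~\ref{thm:main} says that all other defects are nonnegative. Each face $F$ is treated as a $(\dim F)$-lattice $[\emptyset,F]$.

\begin{theorem}[Monotonicity]\label{thm:mono}
Let $T$ be a facet of a $d$-lattice $L$, and let $1\leq k\leq d-1$. Then
\begin{equation*}
 \delta_k(L)\geq\delta_k(T)+\delta_{k-1}(T).
\end{equation*}
\end{theorem}
Theorem~\ref{thm:main} follows by induction on $d$. For convex polytopes and $k=1$, Theorem~\ref{thm:mono} is an instance of the monotonicity of toric $g$-numbers; cf.~\cite{BM99}.

\begin{theorem}\label{thm:eq}
If $\delta_k(L)=0$ for some $1\leq k\leq d-1$, then $\delta_1(L)=0$.
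\end{theorem}

\begin{example}\label{ex:sharp}
Theorem~\ref{thm:mono} is an equality when $L$ is a pyramid over $T$. Thus all defects vanish for iterated pyramids over stacked polytopes. An iterated pyramid over a $j$-dimensional stacked polytope with $j+2$ vertices, $j\geq2$, has $e_j>0$. It therefore violates~\eqref{eq:main} or~\eqref{eq:facets} if the weight on $e_j$ there is lowered.
\end{example}

\begin{question}
Do the defects of a polyhedral manifold of dimension at least $3$ grow at least linearly in its first Betti number, as they do for triangulated manifolds~\cite{NS09}?
\end{question}

\subsection{Contractions}\label{sec:intro:contr}
Contracting an edge of a triangulated $(d-1)$-manifold removes at least $\binom dk$ faces of dimension $k$. Edge contractions are a standard tool in rigidity theory~\cite{Fog88,Whi90}. However, a contraction of a $d$-lattice need not be a lattice. We therefore do not form the quotient, and only define a number that measures what it would lose.

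A set of vertices is \emph{connected} if it induces a connected subgraph of the graph of $L$. For $S\subseteq V$, let $r(S)$ be the number of edges in a spanning forest of the subgraph induced by $S$. Let $\Ch_k(L)$ be the $\mathbb F_2$-vector space with basis the $k$-faces. For a face $G$ of dimension $k$, set $v_k(G):=G\in\Ch_k(L)$. For a face $G$ of dimension $k+1$, let $v_k(G)\in\Ch_k(L)$ be the sum of the facets of $G$.

\begin{definition}
Let $Y\subseteq V$. For a face $G$, set $q_Y(G):=\min(r(G\cap Y),e(G))$. We say that $G$ is \emph{$Y$-collapsed} if $|G\setminus Y|<\dim G$. Let $K_k(L,Y)\subseteq\Ch_k(L)$ be spanned by the vectors $v_k(G)$ for all $Y$-collapsed faces $G$ of dimensions $k$ and $k+1$. The \emph{loss} of $Y$ is
\begin{equation*}
 \la_k(L,Y):=\dim K_k(L,Y)+\sum_{\dim G\in\{k,k+1\}}q_Y(G).
\end{equation*}
\end{definition}

\begin{theorem}\label{thm:loss}
Let $L$ be a $d$-lattice, $d\geq1$, and let $Y\subseteq V$ be a nonempty connected set that is disjoint from some facet. Then for all $0\leq k\leq d$, we have
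\begin{equation*}
 \la_k(L,Y)\geq\binom dk(|Y|-1).
\end{equation*}
\end{theorem}

\begin{example}
Let $Y$ be a facet of the $3$-cube and let $k=1$. The four edges in $Y$ span $K_1(L,Y)$, and each of the five squares meeting $Y$ has $q_Y=1$. Thus $\la_1(L,Y)=9=3(|Y|-1)$.
\end{example}

We deduce Theorems~\ref{thm:mono} and~\ref{thm:eq} from Theorem~\ref{thm:loss} in Section~\ref{sec:lattices}, and prove Theorem~\ref{thm:loss} in Sections~\ref{sec:contacts}--\ref{sec:loss}.

\section{Lattices and their defects}\label{sec:lattices}

\subsection{Connectivity}
We begin with some standard properties of a $d$-lattice $L$. The dual of $L$ and the intervals of $L$ satisfy the same axioms, and an interval of rank $3$ is the face lattice of a polygon.

If $E\leq F<G$, then some cover of $E$ lies below $G$ but not below $F$. To see this, we may assume that $F$ is a facet of $G$ and $F\neq E$. Choose a facet $R\geq E$ of $F$, let $F'$ be the other facet of $G$ containing $R$, and apply induction to $E\leq R<F'$. This observation has three consequences, which we use without reference.
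\begin{itemize}
\item Faces are determined by their vertex sets, and meets are intersections.
\item If $F\subsetneq G$ are faces, then each vertex of $F$ has a neighbor in $G\setminus F$.
\item An interval of rank $\ell$ has at least $\binom \ell i$ elements of rank $i$, by induction on $\ell$.
\end{itemize}
A set $S\subseteq V$ \emph{spans} the smallest face containing it.

The next lemma is a form of Balinski's theorem~\cite{Bal61}; cf.~\cite{Bar73a,BV15}.
\begin{lemma}\label{lem:conn}
Let $L$ be a $d$-lattice, $d\geq1$.
\begin{enumerate}
\item\label{conn:primal} Let $\Om$ be a set of at most $d-1$ nonempty faces. The vertices and edges that contain no member of $\Om$ form a connected graph.
\item\label{conn:dual} Let $\Om$ be a set of at most $d-1$ faces other than $V$. The facets that lie in no member of $\Om$ are connected through the ridges that lie in no member of $\Om$.
\item\label{conn:face} For each face $F\neq V$, the set $V\setminus F$ is connected.
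\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $d$, the case $d=1$ being clear.

\ref{conn:primal}: For $\Om=\emptyset$, the claim holds because the proper faces have connected graphs and $L\setminus\{\emptyset,V\}$ is connected. Suppose it holds for $\Om$ with $|\Om|\leq d-2$, and let us add a face $\omega$. We may assume that $\omega$ is a vertex or an edge containing no member of $\Om$. An edge $\omega$ lies in at least $d-1$ polygons, and each member of $\Om$ lies in at most one of them. So we can bypass $\omega$ along a polygon that contains no member of $\Om$. If $\omega$ is a vertex, apply the induction hypothesis to $[\omega,V]$ and the faces $\omega\vee\omega'$ for $\omega'\in\Om$. The remaining edges at $\omega$ are connected through polygons containing no member of $\Om$, and we bypass $\omega$ along these polygons.

\ref{conn:dual}: This is \ref{conn:primal} for the dual lattice.

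\ref{conn:face}: We may assume $F\neq\emptyset$. Let $u\in F$. By induction applied to $[u,V]$, the edges from $u$ to $V\setminus F$ are connected through polygons that meet $F$ only in $u$. So the neighbors of $u$ in $V\setminus F$ lie in one component of $V\setminus F$. Each edge of $F$ lies in a polygon that meets $F$ only in that edge, so this component does not depend on $u$. Since $V$ is connected, there is no other component.
\end{proof}

\begin{corollary}\label{cor:sep}
Let $G$ be a face and $S\subseteq G$. If $G\setminus S$ is disconnected, then $|S|\geq\dim G$ and $S$ spans $G$.
\end{corollary}
\begin{proof}
The first claim follows from Lemma~\ref{lem:conn}\ref{conn:primal}. If $S$ lies in a face $F\subsetneq G$, then each vertex of $G\setminus S$ belongs to or is adjacent to the connected set $G\setminus F$, a contradiction.
\end{proof}

For a facet $T$ and $k\geq1$, define a linear map $\pi_T:\Ch_k(L)\to\Ch_{k-1}(T)$ by sending a $k$-face $H$ to $H\cap T$ if $\dim(H\cap T)=k-1$, and to $0$ otherwise.

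\begin{lemma}\label{lem:pi}
Let $\dim G\in\{k,k+1\}$. Then $\pi_T(v_k(G))=v_{k-1}(G\cap T)$ if $G\cap T$ is a facet of $G$, and $\pi_T(v_k(G))=0$ otherwise.
\end{lemma}
\begin{proof}
Only the case $\dim G=k+1$ and $G\not\subseteq T$ needs proof. A $(k-1)$-face of $G\cap T$ lies in two facets of $G$. If $G\cap T$ is a facet of $G$, then exactly one of the two is not contained in $T$. Otherwise neither is contained in $T$, and their images cancel.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mono}}
The set $Y:=V\setminus T$ is connected by Lemma~\ref{lem:conn}\ref{conn:face}. Write $N_k:=f_k+e_k+e_{k+1}$. By definition,
\begin{equation}\label{eq:rest}
 N_k(L)-\la_k(L,Y)=\dim\bigl(\Ch_k(L)/K_k(L,Y)\bigr)+\sum_{\dim G\in\{k,k+1\}}\bigl(e(G)-q_Y(G)\bigr).
\end{equation}
For each face $F\subseteq T$, choose a cover $F^+\not\subseteq T$, so that $F^+\cap T=F$. All terms of the sum in~\eqref{eq:rest} are nonnegative. A face $G\subseteq T$ contributes $e(G)$. A face $G=F^+$ contributes at least $e(G)-(|G\cap Y|-1)=e(F)$.

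The coordinate projection and $\pi_T$ together give a surjection $\Ch_k(L)\to\Ch_k(T)\oplus\Ch_{k-1}(T)$. A $Y$-collapsed face has no facet in $T$, so this surjection vanishes on $K_k(L,Y)$ by Lemma~\ref{lem:pi}. Thus~\eqref{eq:rest} is at least $N_k(T)+N_{k-1}(T)$. Since $|Y|-1=e(V)-e(T)$, Theorem~\ref{thm:loss} gives
\begin{equation*}
 N_k(L)\geq N_k(T)+N_{k-1}(T)+\binom dk\bigl(e(V)-e(T)\bigr).
\end{equation*}
By Pascal's rule, this is the desired inequality. \qed

\subsection{Proof of Theorem~\ref{thm:eq}}
We may assume $k\geq2$, and we use induction on $d$. By Theorems~\ref{thm:main} and~\ref{thm:mono}, each facet $T$ has $\delta_{k-1}(T)=0$, and hence $\delta_1(T)=0$. Applying Theorem~\ref{thm:mono} repeatedly, we get $\delta_1(F)=0$ for all faces $F\neq V$ of positive dimension.

For a $j$-face $F$, set $h(F):=\delta_1(F)-e_2(F)=f_1(F)-j|F|+\binom{j+1}2$. In the lattice $[u,V]$, the excess of $F$ is the degree of the vertex $u$ in $F$ minus $j$. These numbers add up over $u\in F$ to $2h(F)+je(F)$. It follows that
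\begin{equation}\label{eq:MPW}
 \sum_{u\in V}\delta_{k-1}([u,V])=(k+1)\delta_k(L)+2\sum_{\dim F\in\{k,k+1\}}h(F)-2\binom{d-1}{k-1}h(V).
\end{equation}
Each $2$-face lies in at least $\binom{d-2}{k-2}+\binom{d-2}{k-1}=\binom{d-1}{k-1}$ faces of dimensions $k$ and $k+1$. So the sum of $h(F)$ in~\eqref{eq:MPW} is at most $\delta_1(L)-\binom{d-1}{k-1}e_2(L)$. The left hand side of~\eqref{eq:MPW} is nonnegative and $\delta_k(L)=0$. Therefore $\bigl(\binom{d-1}{k-1}-1\bigr)\delta_1(L)\leq0$, which forces $\delta_1(L)=0$. \qed

\section{Contacts}\label{sec:contacts}
To prove Theorem~\ref{thm:loss}, we will remove from $Y$ a connected set $A$ that lies in a facet, in the spirit of the connectivity arguments of~\cite{Bar71,Bar73b}. Joining $A$ back to a component of $Y\setminus A$ should account for a loss of $\binom dk$. In this section we find $\binom dk$ faces that supply it.

\subsection{Thick sets}
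Given a set $\Om$ of faces, we call a face \emph{$\Om$-free} if it lies in no member of $\Om$. We omit $\Om$ from this and later terms when it is clear. If $F$ is free, then each member of $\Om$ contains at most one facet of $F$.

\begin{definition}
Let $C$ be a nonempty connected subset of a face $F$, and let $N_F(C)$ be the set of vertices in $F\setminus C$ with a neighbor in $C$. We say that $C$ is \emph{$\Om$-thick in $F$} if $F$ is free, and either $C$ is disjoint from some free facet of $F$, or $C\cup N_F(C)\neq F$.
\end{definition}

\begin{lemma}\label{lem:thick}
Let $C$ be $\Om$-thick in $F$.
\begin{enumerate}
\item\label{thick:N} We have $|N_F(C)|\geq\dim F$. Either $N_F(C)$ spans $F$, or $N_F(C)=F\setminus C$ is a free facet of $F$. In particular, $N_F(C)$ lies in no member of $\Om$.
\item\label{thick:her} If $|\Om|<\dim F$, then $F$ has a facet $H$ such that some component of $C\cap H$ is $\Om$-thick in $H$.
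\end{enumerate}
\end{lemma}
\begin{proof}
\ref{thick:N}: If $C\cup N_F(C)\neq F$, apply Corollary~\ref{cor:sep}. Otherwise $N_F(C)=F\setminus C$ contains a free facet, so it equals that facet or spans $F$.

\ref{thick:her}: Each vertex of $F$ lies in at least $\dim F$ facets of $F$, and hence in a free one. Suppose some free facet is disjoint from $C$. By Lemma~\ref{lem:conn}\ref{conn:dual}, some free ridge of $F$ lies in a facet disjoint from $C$ and in a facet $H$ meeting $C$. This $H$ is as required. If all free facets meet $C$, take a free facet $H$ through a vertex outside $C\cup N_F(C)$.
\end{proof}

\subsection{Passing to a facet}
For the rest of Section~\ref{sec:contacts}, fix a facet $T$ of $L$ and disjoint sets $A\subseteq T$ and $B\subseteq V$ such that
\begin{itemize}
\item $A$ is connected and is disjoint from some facet of $T$;
\item some edge of $L$ joins $A$ to $B$, but no edge of $T$ does.
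\end{itemize}
For a face $F$ and $u\in F\cap A$, let $C(F,u)$ be the component of $F\cap A$ containing $u$. We say that $F$ is \emph{open at $u$} if some edge of $F$ joins $C(F,u)$ to $B$. In this case, all faces containing $F$ are open at $u$. Faces of $T$ are never open.

\begin{definition}
An \emph{$\Om$-contact} is a triple $(G,F,u)$, where $F$ is an $\Om$-free facet of a face $G$ and $u\in F\cap A$, such that
\begin{itemize}
\item $G$ is open at $u$ and $F$ is not;
\item if $F\subseteq T$, then $C(F,u)$ is $\Om$-thick in $F$.
\end{itemize}
\end{definition}
For example, $(V,T,u)$ is a $\emptyset$-contact for each $u\in A$.

\begin{lemma}\label{lem:step}
Let $(G,F,u)$ be an $\Om$-contact with $|\Om|\leq\dim G-2$.
\begin{enumerate}
\item\label{step:ex} There is an $\Om$-contact $(G',F',u')$ such that $G'$ is a facet of $G$ and $u'\in C(G,u)$.
\item\label{step:keep} For any such contact with $G'\neq F$, the triple $(G,F,u)$ is an $(\Om\cup\{G'\})$-contact.
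\item\label{step:switch} If $|\Om|\leq\dim G-3$, then we can arrange $G'\neq F$, possibly after replacing $(G,F,u)$ with another $\Om$-contact $(G,\tilde F,u)$.
\end{enumerate}
\end{lemma}
\begin{proof}
\ref{step:ex}: Let $D:=C(G,u)$, and suppose that there is no such contact. Call a free ridge $R$ of $G$ \emph{blocking} if $R\subseteq T$ and, for some $y\in R\cap D$, the set $C(R,y)$ is not thick in $R$ while some facet of $G$ containing $R$ is open at $y$. In this case $C(R,y)$ equals $R\cap A$, and it meets every free facet of $R$. Our assumption reads as follows.
\begin{equation}\label{eq:assume}
\parbox{0.85\textwidth}{If a facet $H$ of $G$ is open at $y\in D$, then each free facet of $H$ containing $y$ is open at $y$ or blocking.}
\end{equation}

Let $R$ be blocking. It has at least $\dim G-1$ facets, so it has a free one. Let $E$ be any free facet of $R$, and choose $y\in E\cap A$. The facets and ridges of $G$ containing $E$ are free and form a cycle. Since $G\not\subseteq T$, the members of this cycle that lie in $T$ are either $R$ alone, or the facet $G\cap T$ together with $R$ and one more ridge $R'$. The other members form a path that contains a facet open at $y$ and no blocking ridge. By~\eqref{eq:assume}, the whole path is open at $y$. In the first case, both facets of $G$ containing $R$ are open at the vertices of $R\cap A$. In the second case, $R'$ is blocking by~\eqref{eq:assume}. By Lemma~\ref{lem:conn}\ref{conn:dual}, all free facets of $G\cap T$ are then blocking.

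Consider the pairs $(H,y)$, where $H$ is a free facet of $G$ and $y\in H\cap D$. Call such a pair \emph{reached} if $H$ is open at $y$, or if $H\subseteq T$ and all free facets of $H$ are blocking. This property is preserved when we move $y$ along an edge inside $H\cap A$. By~\eqref{eq:assume} and the previous paragraph, it is also preserved when we move $H$ across a free ridge containing $y$. For fixed $y$, moves of the second kind connect all pairs $(H,y)$, by Lemma~\ref{lem:conn}\ref{conn:dual} for $[y,G]$. Each edge of $G$ lies in at least $\dim G-1$ facets of $G$, hence in a free one. Applying this to the edges inside $D$, we see that all pairs are connected by moves. Applying it to an edge from $D$ to $B$, we see that some pair is reached.

Thus $(F,u)$ is reached. Since $F$ is not open at $u$, we have $F\subseteq T$ and all free facets of $F$ are blocking. But $C(F,u)$ is thick in $F$, contradicting Lemma~\ref{lem:thick}\ref{thick:her}.

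\ref{step:keep}: Clearly $F\not\subseteq G'$. If $F\subseteq T$, then $F=G\cap T$ and $C(F,u)=C(G,u)$. So $G'\cap F$ is a proper face of $F$ that meets $C(F,u)$, and it contains no facet of $F$ disjoint from $C(F,u)$. Thus $C(F,u)$ remains thick.

\ref{step:switch}: Suppose that \ref{step:ex} produced $G'=F$. Then $F\not\subseteq T$. At least $\dim G-1\geq|\Om|+2$ facets of $F$ contain $u$, so one of them, say $R$, is free and not contained in $T$. Let $\tilde F$ be the other facet of $G$ containing $R$. If $\tilde F$ is open at $u$, replace $(G',F',u')$ with $(\tilde F,R,u)$. Otherwise replace $F$ with $\tilde F$.
\end{proof}

\subsection{Counting contacts}
\begin{proposition}\label{prop:seq}
For $1\leq k\leq d-1$, there is a sequence of $\binom dk$ quadruples $(G_i,F_i,u_i,\Om_i)$ with $\dim G_i\in\{k,k+1\}$ and $|\Om_i|\leq k$, such that:
\begin{enumerate}
\item\label{seq:tri} $G_i$ is $\Om_i$-free, while each $G_h$ with $h<i$ lies in a member of $\Om_i$;
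\item\label{seq:con} $(G_i,F_i,u_i)$ is a $\emptyset$-contact, and it is an $\Om_i$-contact if no edge of $F_i$ joins $A$ to $B$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $(G,F,u)$ be an $\Om$-contact with $n:=\dim G\geq k+1$ and $\ell:=|\Om|\leq k$. By induction on $n-\ell$, we construct such a sequence of length $\binom{n-\ell}{k-\ell}$ with $G_i\subseteq G$ and $\Om_i\supseteq\Om$. The proposition is the case of the $\emptyset$-contact $(V,T,u)$.

Suppose $n\geq k+2$. Lemma~\ref{lem:step} gives a contact $(G',F',u')$, from which we obtain $\binom{n-1-\ell}{k-\ell}$ terms. If $\ell=k$, we are done. Otherwise $\ell\leq n-3$, so we may assume that $(G,F,u)$ is an $(\Om\cup\{G'\})$-contact. It supplies $\binom{n-\ell-1}{k-\ell-1}$ more terms, which we append.

Suppose $n=k+1$, so that we need $k+1-\ell$ terms. If $\ell=k$, take $(G,F,u,\Om)$. Otherwise Lemma~\ref{lem:step} gives a first term $(G',F',u',\Om)$. If $\ell\leq k-2$, we continue with $\Om\cup\{G'\}$ as before. If $\ell=k-1$, the second and last term is $(G,F,u,\Om\cup\{G'\})$. It satisfies \ref{seq:con} by Lemma~\ref{lem:step}\ref{step:keep}, since $G'=F$ is possible only if some edge of $F$ joins $A$ to $B$.
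\end{proof}

\section{The loss of a connected set}\label{sec:loss}
We now prove Theorem~\ref{thm:loss}, by induction on $d$ and then on $|Y|$. For $k=0$, the boundaries of the edges inside $Y$ span a space of dimension $|Y|-1$. For $k=d$, we have $q_Y(V)=|Y|-1$ since $|V\setminus Y|\geq d$. So assume $1\leq k\leq d-1$.

\subsection{Splitting along a facet}
Let $X:=V\setminus Y$. By Lemma~\ref{lem:conn}\ref{conn:dual}, there is a facet $T$ that meets $Y$ and contains a ridge disjoint from $Y$. Let $A$ be a component of $T\cap Y$, and let $B_1,\dots,B_m$ be the components of $B:=Y\setminus A$, where $m\geq0$. We refer to the indices $1,\dots,m$ as \emph{colors}.

\begin{proposition}\label{prop:split}
We have
\begin{equation*}
 \la_k(L,Y)\geq\sum_{j=1}^m\la_k(L,B_j)+\la_k(T,A)+\la_{k-1}(T,A)+m\binom dk.
\end{equation*}
\end{proposition}
The induction hypothesis applies to $(L,B_j)$ and to $(T,A)$. It shows that the right hand side is at least $\binom dk\bigl((|B|-m)+(|A|-1)+m\bigr)$. Thus Proposition~\ref{prop:split} implies Theorem~\ref{thm:loss}.

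Corollary~\ref{cor:sep} gives two facts that we will use repeatedly.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} If a face $G$ meets two of the sets $B_j$, then $|G\setminus B|\geq\dim G$ and $G\setminus B$ spans $G$.
\item\label{S2} If a face $F\subseteq T$ meets both $A$ and $B$, then $|F\cap X|\geq\dim F$.
\end{enumerate}
So a $B_j$-collapsed face meets no other $B_i$, and an $A$-collapsed face of $T$ is disjoint from $B$. All facets of a $B_j$-collapsed face meet $B_j$. Hence the summands of
\begin{equation*}
 K:=K_k(T,A)\oplus K_k(L,B_1)\oplus\cdots\oplus K_k(L,B_m)\subseteq K_k(L,Y)
\end{equation*}
have disjoint supports, and the sum is indeed direct. Also, each face $F\subseteq T$ meeting $A$ satisfies
\begin{equation}\label{eq:qA}
 0\leq q_A(F)\leq|F\setminus B|-\dim F-1.
\end{equation}
Indeed, the right hand side is $e(F)$ if $F\cap B=\emptyset$, and is at least $|F\cap A|-1$ otherwise, by~\ref{S2}.

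\subsection{Budgets and costs}
Let $G$ be a face of dimension $n\in\{k,k+1\}$. Set $s:=|G\setminus B|$. Let $t$ be the number of sets $B_j$ that meet $G$, and let $t'\leq t$ be the number of those joined to $A$ by an edge of $G$. The \emph{budget} of $G$ is $b(G):=q_Y(G)-\sum_jq_{B_j}(G)$.

\begin{lemma}\label{lem:budget}
We have $b(G)\geq\min\bigl(r(G\cap A)+t',\ \max(s+t-n-1,0)\bigr)$.
\end{lemma}
\begin{proof}
We have $\sum_jq_{B_j}(G)\leq q_B(G)$. This is clear for $t\leq1$, and for $t\geq2$ it holds because $r(G\cap B)<e(G)$ by~\ref{S1}. Therefore
\begin{equation*}
 b(G)\geq q_Y(G)-q_B(G)=\min\bigl(r(G\cap Y)-r(G\cap B),\ \max(e(G)-r(G\cap B),0)\bigr).
\end{equation*}
It remains to note that $r(G\cap Y)\geq r(G\cap B)+r(G\cap A)+t'$ and $r(G\cap B)\leq|G|-s-t$.
\end{proof}

We make three choices. First, choose a set $\Ecal$ of $A$-collapsed faces of $T$ of dimensions $k-1$ and $k$ such that the vectors $v_{k-1}(F)$, $F\in\Ecal$, form a basis of $K_{k-1}(T,A)$. Set $\eps(F):=1$ for $F\in\Ecal$ and $\eps(F):=0$ otherwise. Second, for each face $F\subseteq T$ of dimension $k-1$ or $k$ that meets $A$, choose a cover $F^+\not\subseteq T$. Third, for each color $j$, fix a sequence as in Proposition~\ref{prop:seq} for $T$, $A$, and $B_j$. A face occurs as some $G_i$ at most once in each sequence. Let $w(G)\leq t'$ be the number of sequences in which $G$ occurs.

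The \emph{cost} of a face $G\subseteq T$ is $c(G):=q_A(G)$. The cost of a face $G\not\subseteq T$ is
\begin{equation*}
 c(G):=p(G)+w(G),\qquad\text{where}\quad p(G):=\begin{cases}q_A(F)+\eps(F),&\text{if $G=F^+$,}\\0,&\text{otherwise.}\end{cases}
\end{equation*}
By construction,
\begin{equation}\label{eq:cost}
 \dim K_k(T,A)+\sum_{\dim G\in\{k,k+1\}}c(G)=\la_k(T,A)+\la_{k-1}(T,A)+m\binom dk.
\end{equation}
We say that $G$ is \emph{deficient} if $c(G)>b(G)$.

\begin{lemma}\label{lem:def}
Let $G$ be deficient. Then $c(G)=b(G)+1$, the face $G$ is $Y$-collapsed, and it has one of the following types.
\begin{enumerate}[label=\normalfont(\Roman*)]
\item $G=F^+$ for some $F\in\Ecal$.
\item $w(G)=t\geq1$, $s=n$, and $G\cap X\not\subseteq T$.
\item $w(G)=t=1$, the contact $(G,F,u)$ has $F=G\cap T$, the set $F\cap A$ is connected, and $G\cap X=N_F(F\cap A)$ has $n-1$ elements.
\end{enumerate}
\end{lemma}
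\begin{proof}
The face $G$ meets $A$ since $c(G)>0$. By Lemma~\ref{lem:budget} and~\eqref{eq:qA}, we have $G\not\subseteq T$. If $F\in\Ecal$, then $F\cap A$ is connected by Corollary~\ref{cor:sep}, and $e(F)\leq|F\cap A|-2$. It follows that $p(G)\leq r(G\cap A)$ in all cases, so $c(G)\leq r(G\cap A)+t'$. By Lemma~\ref{lem:budget}, we get
\begin{equation*}
 s+t-n\leq c(G)\leq|G\cap A|-1+t.
\end{equation*}
Thus $|G\cap X|<n$, that is, $G$ is $Y$-collapsed. It suffices to show that $c(G)\leq s+t-n$, with equality only for the three types.

Let $z:=|(G\cap X)\setminus T|$, so that $z+t\geq1$. If $G=F^+$, then~\eqref{eq:qA} gives $p(G)\leq s-z-n+\eps(F)$.

Suppose that $w(G)=0$, or that $z>0$ and $p(G)>0$. Then $G=F^+$ and $c(G)\leq s+t-n-1+\eps(F)$. This gives type (I). In the remaining cases, $G$ belongs to a contact $(G,F,u)$ of some color $j$.

Suppose that $z>0$ and $p(G)=0$. We claim that $s\geq n$. For $t\geq2$, this is~\ref{S1}. For $t=1$, the vertex $u$ and its at least $n-1$ neighbors in $F$ lie outside $B$. Thus $c(G)\leq t\leq s+t-n$, and equality gives type (II).

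Suppose that $z=0$. The set $G\setminus T\subseteq B$ is connected, and each vertex of $G\cap T$ has a neighbor in it. So $t=1$. Since $F$ is not open at $u$, we have $F\subseteq T$, and hence $F=G\cap T$. The set $N_F(C(F,u))$ lies in $X$ and has at least $n-1$ elements by Lemma~\ref{lem:thick}\ref{thick:N}. Thus
\begin{equation*}
 c(G)\leq r(F\cap A)+1\leq|G\cap A|\leq s+1-n,
\end{equation*}
and equality gives type (III).
\end{proof}

Let $G$ have type (III) and color $j$, and set $N:=G\cap X$. Since $F\cap A$ is thick in $F$ and $|N|=\dim F$, there are two possibilities.
\begin{itemize}
\item Type (IIIa): $F$ is disjoint from $B$, and $N$ is a facet of $F$. The other facet $H$ of $G$ containing $N$ then satisfies $H\setminus N\subseteq B_j$.
\item Type (IIIb): $F$ meets $B_j$, and $N$ spans $F$ by Corollary~\ref{cor:sep}.
\end{itemize}

\begin{lemma}\label{lem:unique}
In this situation, $G$ is the only deficient $n$-face that contains $N$ and meets $B_j$.
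\end{lemma}
\begin{proof}
Let $G'$ be another such face. It is $Y$-collapsed, so $G'\cap X=N\subseteq T$. This excludes type (II). It also excludes type (I), since an $(n-1)$-face containing $N$ is not $A$-collapsed. So $G'$ has type (III) and color $j$. By Proposition~\ref{prop:seq} and Lemma~\ref{lem:thick}\ref{thick:N}, applied to the later of $G$ and $G'$, the set $N$ does not lie in the earlier one. This is a contradiction.
\end{proof}

\subsection{Linear independence}
Each deficient face exceeds its budget by one. We show that it contributes one extra dimension to $K_k(L,Y)$.

\begin{lemma}\label{lem:indep}
The vectors $v_k(G)$ of the deficient faces $G$ are linearly independent modulo $K$.
\end{lemma}
\begin{proof}
Suppose that $\sum_{G\in\Scal}v_k(G)\in K$ for a set $\Scal$ of deficient faces. We show in four steps that $\Scal$ is empty. To exclude a face $G$, it suffices to find a linear functional on $\Ch_k(L)$ that equals $1$ on $v_k(G)$ and vanishes on $K$ and on the vectors of all other members of $\Scal$.

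\smallskip
\emph{Step 1: type \textup{(III)} with $n=k+1$.} Let $G$, $F$, $N$, $j$ be as above, so $|N|=k$. Let $\chi$ be the sum of the coefficients of the $k$-faces $H$ that meet $B_j$ and satisfy $H\cap X=N$. In both types (IIIa) and (IIIb), exactly one facet of $G$ is counted. The functional $\chi$ vanishes on $Y$-collapsed $k$-faces and on $K_k(T,A)$. By Lemma~\ref{lem:unique}, it vanishes on the vectors of all other deficient faces.

Let $G'$ be a $B_i$-collapsed $(k+1)$-face containing $N$. Then $G'\setminus B_i=N$, so $F\not\subseteq G'$ and we are in type (IIIa). Thus $N$ is a ridge of $G'$, and the two facets of $G'$ containing it contribute equally to $\chi$. So $\chi$ vanishes on $K$, and $G\notin\Scal$.

\smallskip
\emph{Step 2: type \textup{(IIIa)} with $n=k$.} Now $N$ is a face of dimension $k-2$. For a $k$-face $H$, let $\varphi(H)$ be the parity of the number of faces $E$ with $N\subsetneq E\subsetneq H$ and $E\setminus N\subseteq B_j$. Then $\varphi(G)=1$. A $(k+1)$-face containing such an $E$ has exactly two facets containing $E$, so $\varphi$ vanishes on the vectors of all $(k+1)$-faces. It vanishes on $K_k(T,A)$. For a $B_i$-collapsed $k$-face $H\supseteq N$, we have $H\setminus N\subseteq B_i$, so the count is $0$ or $2$. By Lemma~\ref{lem:unique}, $\varphi$ vanishes on all other deficient $k$-faces. So $G\notin\Scal$.

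\smallskip
\emph{Step 3: type \textup{(I)}.} Let $\pi$ be the map $\pi_T$ followed by the coordinate projection onto the faces that meet $A$ and are disjoint from $B$. By Lemma~\ref{lem:pi}, $\pi(v_k(G))\neq0$ is possible only if $G\cap T$ is a facet of $G$ meeting $A$. By~\eqref{eq:qA}, this requires $|(G\cap T)\setminus B|\geq\dim G$. Thus $\pi$ vanishes on $K$ and on the vectors of type (II). It also vanishes on the $k$-faces of type (IIIb), since $G\cap T$ meets $B$ for those. For $F\in\Ecal$, we have $\pi(v_k(F^+))=v_{k-1}(F)$, and these vectors are independent. So $\Scal$ has no member of type (I).

\smallskip
\emph{Step 4: the remaining faces.} Each member of $\Scal$ now has type (II), or has type (IIIb) and dimension $k$. In particular, it occurs in the sequence of every color that it meets. Suppose $\Scal\neq\emptyset$. Choose a color $j$ met by some member of $\Scal$, and let $(G,F,u,\Om)$ be the last term of the $j$-th sequence with $G\in\Scal$. Set $S:=G\setminus B$. We claim that there is a subset $U\subseteq S$ with the following properties.
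\begin{enumerate}[label=(\alph*)]
\item\label{Ua} $U$ lies in no member of $\Om$.
\item\label{Ub} Exactly one $k$-face $H\subseteq G$ meets $B_j$ and satisfies $H\setminus B=U$.
\item\label{Uc} $|U|\geq k$, and if $|U|=k$, then the face spanned by $U$ has dimension $k-1$ or meets two of the sets $B_i$.
\end{enumerate}
Given $U$, let $\psi$ be the sum of the coefficients of all $k$-faces $H$ that meet $B_j$ and satisfy $H\setminus B=U$. By~\ref{Ub}, $\psi(v_k(G))=1$. Any other member of $\Scal$ that meets $B_j$ precedes $G$ in the $j$-th sequence, so it does not contain $U$ by~\ref{Ua}. Among the generators of $K$, we only need to consider $v_k(G')$ for a $B_j$-collapsed $(k+1)$-face $G'$ with $G'\setminus B_j=U$ and $|U|=k$. By~\ref{Uc}, $U$ then spans a ridge of $G'$, so $\psi$ counts exactly two facets of $G'$. Thus $\psi$ excludes $G$, a contradiction. It remains to find $U$.

Suppose $t=1$. We first check that $S\subseteq F$, that $F$ is $\Om$-free, and that $S$ spans $F$. In type (IIIb) this is clear. In type (II), let $C:=C(F,u)$. The set $C\cup N_F(C)$ is disjoint from $B$ and has at least $n$ elements, so it equals $S$. Thus no edge of $F$ joins $A$ to $B_j$, and $F$ is free by Proposition~\ref{prop:seq}\ref{seq:con}. Moreover, either $S=F$, or $N_F(C)$ spans $F$ by Corollary~\ref{cor:sep}. Now if $n=k$, or if $F$ meets $B_j$, take $U:=S$. Otherwise $n=k+1$ and $F=S$ has $k+1$ vertices. Since $|\Om|\leq k$, it has a free facet, which we take as $U$. The facets of $G$ containing $U$ are $F$ and a face $H$ with $H\setminus U\subseteq B_j$. So \ref{Ua}--\ref{Uc} hold in each case.

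Suppose $t\geq2$. Then $|S|=n$, and $S$ spans the free face $G$ by~\ref{S1}. If $n=k$, take $U:=S$. Let $n=k+1$. Each member of $\Om$ contains at most one $k$-element subset of $S$, so some such subset $U$ satisfies~\ref{Ua}.

To check \ref{Ub} and \ref{Uc}, let $i$ be any color met by $G$, and let $D$ be a component of $G\cap B_i$. Since $t\geq2$, we have $D\cup N_G(D)\neq G$. Apply Lemma~\ref{lem:thick}\ref{thick:her} to $D$ repeatedly, each time with $\Om$ replaced by the set of facets found so far. We obtain facets $H_0,\dots,H_k$ of $G$ and components $D_\ell$ of $D\cap H_\ell$ such that $D_\ell$ is $\{H_0,\dots,H_{\ell-1}\}$-thick in $H_\ell$. We have $N_{H_\ell}(D_\ell)\subseteq S\cap H_\ell\subsetneq S$. By Lemma~\ref{lem:thick}\ref{thick:N}, the sets $N_{H_\ell}(D_\ell)$ are therefore the $k+1$ distinct $k$-element subsets of $S$. So for each color $i$ met by $G$, there is a facet $H$ of $G$ meeting $B_i$ with $H\setminus B=U$, such that either $U$ spans $H$, or $U$ is a facet of $H$ and $H\setminus U\subseteq B_i$. If $U$ spans a facet of $G$, then this facet meets all $t$ colors. Otherwise $U$ is a ridge of $G$, and exactly one of the two facets containing it meets $B_j$. In both cases \ref{Ub} and \ref{Uc} hold.
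\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:split}]
Let $\nu$ be the number of deficient faces. They are $Y$-collapsed, so Lemma~\ref{lem:indep} gives $\dim K_k(L,Y)\geq\dim K+\nu$. By Lemma~\ref{lem:def}, we have $\nu+\sum_Gb(G)\geq\sum_Gc(G)$, where the sums run over all faces of dimensions $k$ and $k+1$. Therefore
\begin{equation*}
 \la_k(L,Y)-\sum_{j=1}^m\la_k(L,B_j)\geq\dim K_k(T,A)+\nu+\sum_Gb(G)\geq\dim K_k(T,A)+\sum_Gc(G).
\end{equation*}
The result follows from~\eqref{eq:cost}.
\end{proof}

\end{document}
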